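\documentclass[11pt,a4paper]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\newtheorem*{corollaryD}{Corollary D}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\DiffGerm}{\mathrm{DiffGerm}}
\newcommand{\EndGerm}{\mathrm{EndGerm}}
\newcommand{\mean}[1]{\big\langle #1\big\rangle}

\title{Inverses of Analytic Mappings on Hilbert Spaces and LB-spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

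\begin{document}
\maketitle

\section*{Abstract}
We settle the question whether Osgood's theorem, that a complex analytic bijection has an analytic inverse, holds in Hilbert space. It holds for homeomorphisms between open subsets of complex Hilbert spaces. It fails for bijections: there is a polynomial bijection of $\ell^2$ whose inverse is nowhere differentiable. On LB-spaces it fails even for polynomial homeomorphisms. As an application, we describe the elements of the Lie group $\DiffGerm(K,X)$, for a Hilbert space $X$, without reference to derivatives.

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

By Osgood's theorem, a complex analytic bijection between open subsets of $\C^n$ has an analytic inverse (see \cite{Ros}). Whether the same is true in Banach spaces, for bijections or at least for homeomorphisms, is an old question of infinite dimensional holomorphy. Injective analytic maps whose image is not open are known to behave badly \cite{Suf,HS}, and maps with Fredholm derivatives can be treated by reduction to finite dimensions \cite{Aur}. We know of no earlier answer to either form of the question for any infinite dimensional Banach space.

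The question comes up whenever one forms groups of analytic maps. Dahmen \cite{Dah} proved a criterion for analyticity on LB-spaces and used it to construct the Lie group $\DiffGerm(K,X)$ of germs of analytic diffeomorphisms around a compact subset $K$ of a Banach space $X$. There, invertibility of a germ is obtained from an estimate on its derivative. Our first theorem is a criterion for analyticity of the inverse which needs no such information.

\begin{theoremA}[Analytic homeomorphisms]
Let $f\colon U\to V$ be an analytic homeomorphism between open subsets of complex Banach spaces $X$ and $Y$. Assume one of the following:
\begin{itemize}
\item[(a)] $X$ and $Y$ are Hilbert spaces;
\item[(b)] more generally, $X$ is $q$-convex and $Y$ is $p$-smooth, where $q<2p$;
\item[(c)] $X=Y=\ell^r$, where $1<r<\infty$.
\end{itemize}
Then $f^{-1}$ is analytic. In particular, $f'(x)$ is an isomorphism for every $x\in U$.
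\end{theoremA}

The terms in (b) are recalled in Section~\ref{sec:prelim}. This case includes $X=Y=L^r(\mu)$ for $1<r<4$. The proof, in Section~\ref{sec:homeo}, shows that the preimage of a complex line satisfies a maximum principle, and then applies a theorem of Rudin.

Continuity of the inverse cannot be omitted. In Section~\ref{sec:bij} we answer the question for bijections in the negative:

\begin{theoremB}[Polynomial bijections]
Let $Y$ be any separable infinite dimensional complex Banach space, for example $Y=\ell^2$. There is a continuous polynomial bijection $f\colon\ell^2\to Y$ of degree at most $6$ such that $f(0)=0$, $f'(0)=0$, and $f'(x)$ is compact for every $x\in\ell^2$. Its inverse is not Gateaux differentiable at any point.
\end{theoremB}

Polynomial \emph{surjections} from $\ell^2$ onto arbitrary separable Banach spaces are known \cite{Haj}. We start from a map of the same kind, $x\mapsto\sum x_k^6v_k$, and make it injective without losing a point of the image.

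Theorem~A does not pass to direct limits of Hilbert spaces. Let $s'$ be the space of complex sequences of polynomial growth. In Section~\ref{sec:LB} we prove:

\begin{theoremC}[A polynomial homeomorphism of an LB-space]
Let $E=\bigoplus_{\N}s'$, which is a direct limit of a sequence of Hilbert spaces with compact bonding maps. There is a polynomial homeomorphism $f\colon E\to E$ of degree $3$ such that $f'(0)$ is not injective. In particular, $f^{-1}$ is not analytic.
\end{theoremC}

The construction uses Douady's idea \cite{Dou} of realizing a compact metric space as an analytic set by means of the characters of a function algebra.

Section~\ref{sec:germs} contains applications, among them the following.

\begin{corollaryD}[Germs of diffeomorphisms]
Let $K$ be a non-empty compact subset of a complex Hilbert space $X$. The germ around $K$ of an analytic map fixing $K$ pointwise belongs to $\DiffGerm(K,X)$ if and only if it has an injective and open representative. For $X=\ell^2$ and $K=\{0\}$, it is not sufficient that the germ be represented by an analytic bijection of $X$.
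\end{corollaryD}

One part of the problem remains open: we do not know whether Theorem~A holds for all Banach spaces, for instance for $c_0$, $\ell^1$ or $L^4[0,1]$.

\section{Preliminaries and notation}\label{sec:prelim}

\subsection*{Analytic mappings}
All spaces are complex, and analytic means complex analytic; see \cite{BS,Din,GN}. A map on an open subset of a locally convex space is analytic if and only if it is continuous and its restrictions to complex lines are analytic \cite[Theorem 6.2]{BS}. Continuous polynomials are analytic. We use two classical results.

\begin{theorem}[Rudin {\cite[Theorem 12.13]{Rud}}]\label{thm:rudin}
Let $\mathcal M$ be a vector space of continuous functions on a closed disc $\{|z|\le R\}$ which contains $1$ and is stable under multiplication by $z$. If $|u|$ attains its maximum on the boundary circle for every $u\in\mathcal M$, then every $u\in\mathcal M$ is analytic in the open disc.
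\end{theorem}

\begin{theorem}[Pe{\l}czy\'nski \cite{Pel}]\label{thm:pel}
Let $1\le m<r<\infty$ with $m\in\N$. A continuous $m$-homogeneous polynomial $\ell^r\to\C$ tends to $0$ along every weakly null sequence.
\end{theorem}

\subsection*{Geometry of Banach spaces}
\begin{definition}
Let $1<p\le2\le q<\infty$. A Banach space $X$ is \emph{$q$-convex}, and a Banach space $Y$ is \emph{$p$-smooth}, if there are constants $c,C>0$ such that
\begin{align*}
\tfrac12\big(\|x+h\|^q+\|x-h\|^q\big)&\ge\|x\|^q+c\|h\|^q&&(x,h\in X),\\
\tfrac12\big(\|y+k\|^p+\|y-k\|^p\big)&\le\|y\|^p+C\|k\|^p&&(y,k\in Y).
\end{align*}
\end{definition}

Hilbert spaces are $2$-convex and $2$-smooth by the parallelogram law. For $1<r<\infty$, the space $L^r(\mu)$ is $\max(2,r)$-convex and $\min(2,r)$-smooth \cite{BCL}. A $q$-convex space is uniformly convex and hence reflexive.

We write $\mean{\cdot}$ for the mean value over the unit circle $|\zeta|=1$. If $k$ is a continuous function from the circle to a $p$-smooth space and $\mean{k}=0$, then $\mean{\|y-k\|^p}\ge\|y\|^p$ by convexity. Therefore
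\begin{equation}\label{eq:smooth}
\mean{\|y+k\|^p}\le\|y\|^p+2C\mean{\|k\|^p}.
\end{equation}

The following variational principle replaces local compactness.

\begin{theorem}[Stegall \cite{Ste}]\label{thm:stegall}
Let $A$ be a non-empty closed bounded subset of a reflexive Banach space $X$, and let $\Phi\colon A\to\R$ be continuous and bounded. There are continuous real linear functionals $\lambda\colon X\to\R$ of arbitrarily small norm such that $\Phi+\lambda$ attains its maximum on $A$.
\end{theorem}

\begin{theorem}[Ovsepian--Pe{\l}czy\'nski \cite{OP}]\label{thm:OP}
In every separable infinite dimensional Banach space $Y$ there are unit vectors $b_1,b_2,\dots$ with dense linear span, and there is a bounded sequence $b_1^*,b_2^*,\dots$ in $Y^*$ with $b_i^*(b_j)=\delta_{ij}$.
\end{theorem}

In this situation $b_i^*\to0$ uniformly on compact subsets of $Y$.

\subsection*{Locally convex direct limits}
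A direct limit of a sequence of Banach spaces with injective compact bonding maps is called a \emph{Silva space}. A map defined on a Silva space is continuous as soon as it is continuous on each compact set \cite{Flo}. Both $s'$ and $\bigoplus_\N s'$ are Silva spaces. The \emph{boxes}
\[
B_m:=\{x\in\C^\N:|x_j|\le mj^m\text{ for all }j\}\qquad(m\in\N)
\]
are compact in $s'$ and carry the topology of coordinatewise convergence. Every compact subset of $s'$ lies in a box, and every compact subset of $\bigoplus_\N s'$ lies in one of the sets $(B_m)^m\times\{0\}$. Interlacing of sequences gives an isomorphism $(s')^k\cong s'$. A continuous map is \emph{proper} if preimages of compact sets are compact.

\section{Analytic homeomorphisms}\label{sec:homeo}

In this section $X$ and $Y$ are as in Theorem~A. In cases (a) and (b) we put
\[
\psi(x):=\|x\|^q,\qquad N(y):=\|y\|^p .
\]
In case (c) we may assume $r\ge4$, since smaller $r$ are covered by (b). We then put
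\[
\psi(x):=\|x\|^r+\sum_j2^{-j}|x_j|^2,\qquad N(y):=\|y\|^r .
\]
An operator $T$ is \emph{bounded below} if $\inf_{\|h\|=1}\|Th\|>0$.

\begin{lemma}[Moving along an approximate kernel]\label{lem:move}
Let $U\subseteq X$ be open, let $F\colon U\to Y$ be analytic, and let $x\in U$ be such that $F'(x)$ is not bounded below. Let $\eps,M>0$ and $\Psi:=\eps\psi-M\,N\circ F$. Then there are arbitrarily small $h\in X$ with
\[
\mean{\Psi(x+\zeta h)}>\Psi(x).
\]
\end{lemma}

\begin{proof}
Put $y:=F(x)$. For small $h$ let $k_h(\zeta):=F(x+\zeta h)-y$, which has mean value $0$, and let
\[
G(h):=\mean{\psi(x+\zeta h)}-\psi(x),\qquad L(h):=\mean{N(y+k_h)}-N(y).
\]
We have to achieve $\eps G(h)>ML(h)$. Choose unit vectors $h_\nu$ with $F'(x)h_\nu\to0$. The constants $C_i$ below do not depend on $s$ or $\nu$. By Taylor's formula, for each sufficiently small $s\in(0,1)$ we have
\begin{equation}\label{eq:s2}
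\sup_{|\zeta|=1}\|k_{sh_\nu}(\zeta)\|\le C_1s^2\qquad\text{for all large }\nu .
\end{equation}

\emph{Cases (a) and (b).} By $q$-convexity, $G(sh_\nu)\ge cs^q$. By \eqref{eq:smooth} and \eqref{eq:s2}, $L(sh_\nu)\le C_2s^{2p}$ for large $\nu$. Since $q<2p$, it suffices to choose first $s$ small and then $\nu$ large.

\emph{Case (c).} Consider the seminorm $|k|_y:=(\sum_j|y_j|^{r-2}|k_j|^2)^{1/2}$ on $\ell^r$. By H\"older's inequality, $|k|_y^2\le\|y\|^{r-2}\|k\|^2$, and $|\cdot|_y$ tends to $0$ along bounded sequences which tend to $0$ coordinatewise. Taylor's formula gives
\[
|a+b|^r\le|a|^r+r\re(|a|^{r-2}\bar ab)+C_3(|a|^{r-2}|b|^2+|b|^r)\qquad(a,b\in\C).
\]
Summing over the coordinates and averaging, we obtain
\begin{equation}\label{eq:lr}
L(h)\le C_3\mean{|k_h|_y^2+\|k_h\|^r}.
\end{equation}
We may assume that $h_\nu$ converges weakly to some $h$. If $h\ne0$, then $F'(x)h=0$. Hence $L(sh)\le C_4s^4$, whereas $G(sh)\ge s^2\sum_j2^{-j}|h_j|^2$, and we are done.

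Let $h=0$. In the Taylor series $F(x+u)=y+\sum_{m\ge1}F_m(u)$, the sum of the terms with $m\ge r$ is $O(\|u\|^r)$. For $m<r$, Theorem~\ref{thm:pel} shows that $|F_m(h_\nu)|_y\to0$. Hence, for fixed small $s$ and large $\nu$, we have $|k_{sh_\nu}(\zeta)|_y\le C_5s^r$ on the circle. Now \eqref{eq:s2} and \eqref{eq:lr} give $L(sh_\nu)\le C_6s^{2r}$. As $\ell^r$ is $r$-convex, $G(sh_\nu)\ge cs^r$, and we conclude as before.
\end{proof}

Now let $f\colon U\to V$ be an analytic homeomorphism and $g:=f^{-1}$.

\begin{proposition}[Maximum principle on preimages of lines]\label{prop:max}
Let $y_0\in V$, $v\in Y\setminus\{0\}$ and $R>0$ be such that $y_0+zv\in V$ for $|z|\le R$. Put $\gamma(z):=g(y_0+zv)$. For every analytic function $\phi\colon U\to\C$,
\[
\max_{|z|\le R}\re\phi(\gamma(z))=\max_{|z|=R}\re\phi(\gamma(z)).
\]
\end{proposition}

\begin{proof}
After a translation, $y_0=0$. Choose $v^*\in Y^*$ with $v^*(v)=1$ and write
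\[
f(x)=\tau(x)v+F(x),\qquad\text{where }\tau:=v^*\circ f .
\]
We first show that $F'(x)$ is not bounded below for any $x\in U$. For small $z\neq0$, the vector $h_z:=g(f(x)+zv)-x$ is defined and non-zero, and $h_z\to0$ as $z\to0$. Since $F(x+h_z)=F(x)$, we have $\|F'(x)h_z\|=O(\|h_z\|^2)$, as required.

Suppose that the assertion is false. Then there are $x_0=\gamma(z_0)$ and $\eta>0$ with $\re\phi(\gamma(z))\le\re\phi(x_0)-4\eta$ for $|z|=R$. The compact image of $\gamma$ has a bounded neighborhood $W\subseteq U$ which is closed in $X$ and on which $\phi$ is bounded. As $g$ is continuous and the disc is compact, we can choose $\delta>0$ so small that
\[
A:=\{x\in U:|\tau(x)|\le R,\ \|F(x)\|\le\delta\}
\]
is contained in $W$, and that $\re\phi(x)\le\re\phi(x_0)-3\eta$ for all $x\in A$ with $|\tau(x)|=R$. In particular, $A$ is bounded and closed in $X$.

Choose $\eps>0$ such that $\eps\psi\le\eta$ on $A$, and put
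\[
\Phi:=\re\phi+\eps\psi-M\,N\circ F .
\]
Since $F(x_0)=0$, we have $\Phi(x_0)\ge\re\phi(x_0)$. If $M>0$ is large enough, it follows that
\begin{equation}\label{eq:bdry}
\Phi(x)\le\Phi(x_0)-2\eta\quad\text{for all $x\in A$ with $|\tau(x)|=R$ or $\|F(x)\|=\delta$.}
\end{equation}
By Theorem~\ref{thm:stegall}, there is a continuous real linear functional $\lambda$ with $|\lambda|<\eta$ on $A$ such that $\Phi+\lambda$ attains its maximum on $A$, say at $x$. Then $\Phi(x)>\Phi(x_0)-2\eta$, so $x$ is an interior point of $A$ by \eqref{eq:bdry}.

The function $\re\phi+\lambda$ has the mean value property on small circles $x+\zeta h$. Lemma~\ref{lem:move} therefore gives a circle in $A$ on which the mean value of $\Phi+\lambda$ exceeds $(\Phi+\lambda)(x)$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~A]
We keep the notation of Proposition~\ref{prop:max} and its proof. Let $\mathcal M$ be the space of all functions $\phi\circ\gamma$ with $\phi\colon U\to\C$ analytic. It contains $1$. It is stable under multiplication by $z$, because $\tau(\gamma(z))=z$. Applying Proposition~\ref{prop:max} to the functions $e^{i\theta}\phi$, we see that $|\phi\circ\gamma|$ attains its maximum on the boundary circle.

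By Theorem~\ref{thm:rudin}, all functions in $\mathcal M$ are analytic for $|z|<R$. Taking $\phi\in X^*$ shows that $\gamma$ is weakly analytic and hence analytic. Thus $g$ is continuous and analytic on complex lines, and so it is analytic.
\end{proof}

Lemma~\ref{lem:move} is false for $q=2p$, as one sees from $F\colon\ell^{2p}\to\ell^p$, $F(x)=(x_j^2)_j$, at $x=0$. So this argument does not reach the endpoint in (b).

\section{Polynomial bijections}\label{sec:bij}

Let $Y$ be as in Theorem~B. Choose $b_\iota$ and $b_\iota^*$ as in Theorem~\ref{thm:OP}, with $\|b_\iota^*\|\le C$, and let $Y_0$ be the linear span of the $b_\iota$. We regard $\C^k$ as the span of the first $k$ unit vectors $e_1,\dots,e_k$ of $\ell^2$, with $\C^0=\{0\}$. For $x\in\ell^2$ we use the convention $x_0:=1$.

We first describe a class of polynomials which are injective outside an exceptional set. We then choose the parameters recursively in such a way that the exceptional set is mapped bijectively onto the part of $Y$ which is still missing.

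\subsection*{A class of polynomials}
\begin{definition}
A \emph{scheme} is a sequence of triples $(a_k,v_k,\iota_k)_{k\in\N}$, where $a_k\in\C^k$, $v_k\in Y_0$ is a unit vector, and
\[
\iota_k\colon\{1,\dots,k\}\times\{0,\dots,k\}\to\{k,k+1,\dots\}
\]
is injective. We require that the maps $\iota_k$ have pairwise disjoint images and that $b^*_{\iota_k(i,j)}(v_l)=0$ whenever $l\le k$.
\end{definition}

Given the first $k-1$ triples, we can prescribe $a_k$ and $v_k$ freely, since only finitely many values are excluded for $\iota_k$. To a scheme we associate the polynomials
\begin{align*}
Q_{ki}(x)&:=2^{-i}x_k^3\,\frac{x_i-a_{k,i}}{1+|a_{k,i}|}\qquad(1\le i\le k),\\
T_k(x)&:=x_k^6v_k+\sum_{i=1}^k\sum_{j=0}^k2^{-j}x_jQ_{ki}(x)\,b_{\iota_k(i,j)},
\end{align*}
and the map $f:=\sum_kT_k$. Note that $T_k$ depends only on $x_1,\dots,x_k$. For $n\in\N$ and $\|x\|\le n$ we have
\begin{equation}\label{eq:T}
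\|T_k(x)\|\le3n^3|x_k|^3 .
\end{equation}
So the series converges absolutely, and its partial sums are uniformly bounded on bounded sets. Hence $f\colon\ell^2\to Y$ is a continuous polynomial of degree at most $6$, with $f(0)=0$ and $f'(0)=0$.

By \eqref{eq:T}, the polynomials $T_k/x_k^3$ are uniformly bounded on bounded sets. Cauchy's estimates give $\|T_k'(x)\|=O(|x_k|^2)$ for fixed $x$. Thus $f'(x)$ is the sum of a norm convergent series of operators of finite rank, and so it is compact.

We put
\[
\mu_k(x):=\sup_{l>k}|x_l|,\qquad d_k(x):=\max_{1\le i\le k}2^{-i}\frac{|x_i-a_{k,i}|}{1+|a_{k,i}|},
\]
so that $\max_i|Q_{ki}(x)|=|x_k|^3d_k(x)$. The conditions on a scheme imply, for $\|x\|\le n$, that
\begin{equation}\label{eq:read}
\big|b^*_{\iota_k(i,j)}(f(x))-2^{-j}x_jQ_{ki}(x)\big|\le C\sum_{l>k}|x_l|^6\le Cn^2\mu_k(x)^4 .
\end{equation}
Finally, let
\[
A_n:=\{x\in\ell^2:\|x\|\le n,\text{ and for all $k>n$, $x_k=0$ or $d_k(x)\ge1/n$}\}.
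\]
These sets increase with $n$, and their union $A_\infty$ contains every $\C^k$. For $x\in A_n$ and $k>n$ we have
\begin{equation}\label{eq:An}
|x_k|^3\le n\max_i|Q_{ki}(x)| .
\end{equation}

\begin{lemma}[Injectivity]\label{lem:inj}
If $f(a_k)\notin f(\C^{k-1})$ for all $k\in\N$, then $f$ is injective on $A_\infty$.
\end{lemma}

\begin{proof}
We first show by induction that $f$ is injective on $\C^k$. Let $x,x'\in\C^k$ with $f(x)=f(x')$. By \eqref{eq:read}, $x_jQ_{ki}(x)=x_j'Q_{ki}(x')$ for all $i$ and $0\le j\le k$. If some $Q_{ki}(x)$ is non-zero, this gives $x=x'$. Otherwise $x$ and $x'$ lie in the common zero set of the $Q_{ki}$ in $\C^k$, which is $\C^{k-1}\cup\{a_k\}$. On this set $f$ is injective by induction and by hypothesis.

Now suppose that $x,x'\in A_n$, $f(x)=f(x')$ and $x_j\ne x_j'$. Put $\mu_k:=\max(\mu_k(x),\mu_k(x'))$ and let $k>\max(j,n)$. We have
\[
(x_j-x_j')Q_{ki}(x)=\big(x_jQ_{ki}(x)-x_j'Q_{ki}(x')\big)-x_j'\big(Q_{ki}(x)-Q_{ki}(x')\big).
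\]
Applying \eqref{eq:read} with the indices $j$ and $0$, we find $|Q_{ki}(x)|\le C'\mu_k^4$, where $C'$ is independent of $k$ and $i$. The same holds for $x'$. By \eqref{eq:An}, both $|x_k|^3$ and $|x_k'|^3$ are at most $nC'\mu_k^4$. Taking suprema over tails gives $\mu_k^3\le nC'\mu_k^4$ for all large $k$.

Since $\mu_k\to0$, this forces $\mu_k=0$ for some $k$. So $x,x'\in\C^k$, which contradicts the first part of the proof.
\end{proof}

The set $f(A_n)$ depends on the whole scheme. The next lemma shows that whenever a point lies outside it, this is already guaranteed by finitely many triples.

\begin{lemma}[Finite determination]\label{lem:finite}
Fix a scheme, $n\in\N$ and $y\in Y\setminus f(A_n)$. There is $m\in\N$ with the following property: if $\tilde f$ and $\tilde A_n$ belong to any scheme with the same first $m$ triples, then $\|y-\tilde f(x)\|\ge1/m$ for all $x\in\tilde A_n$.
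\end{lemma}

\begin{proof}
Otherwise, for each $m$ there are a scheme with the same first $m$ triples, with associated data $f^{(m)}$ and $A_n^{(m)}$, and a point $x^{(m)}\in A_n^{(m)}$, such that $y^{(m)}:=f^{(m)}(x^{(m)})\to y$. After passing to a subsequence, $x^{(m)}$ converges coordinatewise to some $x$ with $\|x\|\le n$. If $k>n$ and $x_k\ne0$, then $d_k(x^{(m)})\ge1/n$ for large $m$, and so $d_k(x)\ge1/n$. Thus $x\in A_n$. We obtain a contradiction by showing that $f(x)=y$.

Let $0<\theta\le1/(2Cn^3)$. Since the sequence $(y^{(m)})$ is relatively compact, there is $k_0\ge n$ such that $|b_\iota^*(y^{(m)})|\le\theta^3/(2n)$ for all $m$ and all $\iota>k_0$. In every scheme the values of $\iota_k$ are at least $k$. So \eqref{eq:An} and \eqref{eq:read}, with $j=0$, give
\[
|x_k^{(m)}|^3\le\theta^3/2+Cn^3\mu_k(x^{(m)})^4\qquad(k>k_0).
\]
For $k>k_0$, the inequality $\mu_k(x^{(m)})\le\theta$ therefore implies $\mu_{k-1}(x^{(m)})\le\theta$. It holds for large $k$, and so by downward induction $\mu_{k_0}(x^{(m)})\le\theta$ for every $m$. Hence also $\mu_{k_0}(x)\le\theta$.

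By \eqref{eq:T}, the terms with $k>k_0$ contribute at most $3n^5\theta$ in norm to $f^{(m)}(x^{(m)})$, and likewise to $f(x)$. Each term with $k\le k_0$ converges to $T_k(x)$. Thus $\|y-f(x)\|\le6n^5\theta$, and $\theta$ was arbitrarily small.
\end{proof}

\subsection*{The choice of the scheme}
We use a Lusin scheme for $Y$, as in the proof of \cite[Theorem 7.9]{Kec}. Every $F_\sigma$-set is a countable union of closed sets $D_i$ of arbitrarily small diameter. The sets $D_i\setminus\bigcup_{j<i}D_j$ partition it and are again $F_\sigma$-sets. Iterating this, we obtain a countable tree with root $Y$, whose nodes are labelled by non-empty subsets of $Y$, such that:
\begin{itemize}
\item the children of a node partition it, and their closures are contained in it;
\item a node of generation $t\ge1$ has diameter at most $2^{-t}$.
\end{itemize}
As $Y$ is complete, taking intersections is a bijection from the set of infinite branches onto $Y$. Enumerate the nodes other than the root as $c_1,c_2,\dots$, with every node after its ancestors. Let $t(k)$ be the generation of $c_k$.

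We now choose the triples recursively and at the same time \emph{mark} some nodes. Put $a_0:=0$ and $y_0:=0$. Suppose that the first $k-1$ steps are complete. They determine $f$ on $\C^{k-1}$. Step $k$ has two parts.
\begin{enumerate}
\item Let $n-1$ be the number of marked proper ancestors of $c_k$. Mark $c_k$ if and only if $c_k\cap\tilde f(\tilde A_n)=\emptyset$ for \emph{every} scheme which begins with the $k-1$ triples already chosen.
\item Let $\pi(k)$ be the index of the last marked proper ancestor of $c_k$, or $0$ if there is none. The set $f(\C^{k-1})$ lies in a finite dimensional subspace. So we can choose $y_k\in Y_0\setminus f(\C^{k-1})$ at distance less than $2^{-t(k)}$ from $c_k$. Put
\[
\eps_k:=\|y_k-y_{\pi(k)}\|^{1/6},\qquad v_k:=\frac{y_k-y_{\pi(k)}}{\eps_k^6},\qquad a_k:=a_{\pi(k)}+\eps_ke_k,
\]
and choose any admissible $\iota_k$.
\end{enumerate}
Inductively we have $f(a_l)=y_l$ for $l<k$. Hence $\eps_k>0$, and since $Q_{ki}(a_k)=0$,
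\[
f(a_k)=f(a_{\pi(k)})+\eps_k^6v_k=y_k .
\]
The resulting scheme thus satisfies the hypothesis of Lemma~\ref{lem:inj}.

A \emph{chain} is an infinite sequence $\kappa=(k_1,k_2,\dots)$ in $\N$ with $\pi(k_1)=0$ and $\pi(k_{n+1})=k_n$. Equivalently, it lists all marked nodes on a branch which has infinitely many of them. Let $y_\kappa\in Y$ be the point belonging to this branch. Distinct chains give distinct points. By the marking rule, $c_{k_n}\cap f(A_n)=\emptyset$ for each $n$, and therefore
\begin{equation}\label{eq:outside}
y_\kappa\notin f(A_\infty).
\end{equation}
Moreover $\|y_{k_{n+1}}-y_{k_n}\|\le3\cdot2^{-n}$. So $a_\kappa:=\sum_n\eps_{k_n}e_{k_n}=\lim_na_{k_n}$ exists in $\ell^2$, and
\begin{equation}\label{eq:chain}
f(a_\kappa)=\lim_ny_{k_n}=y_\kappa .
\end{equation}

\begin{lemma}\label{lem:exceptional}
Every $x\in\ell^2\setminus A_\infty$ is of the form $a_\kappa$ for a chain $\kappa$.
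\end{lemma}

\begin{proof}
There are indices $l_\nu\to\infty$ with $x_{l_\nu}\ne0$ and $d_{l_\nu}(x)\to0$. So $x$ has infinite support, and $a_{l_\nu}\to x$ coordinatewise. By construction, the $i$-th coordinate of any $a_l$ is $0$ or $\eps_i$. In the second case, the first $i$ coordinates of $a_l$ are those of $a_i$. Thus each coordinate of $a_{l_\nu}$ is eventually constant, and for every $i$ in the support of $x$ we have $(x_1,\dots,x_i)=a_i$. Hence the support of $x$, in increasing order, is a chain $\kappa$, and $x=a_\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem~B]
By Lemmas~\ref{lem:inj} and~\ref{lem:exceptional}, together with \eqref{eq:outside} and \eqref{eq:chain}, the map $f$ is injective.

To prove surjectivity, let $y\in Y\setminus f(A_\infty)$. Suppose that the branch of $y$ contains only finitely many marked nodes, say $n-1$. Take $m$ from Lemma~\ref{lem:finite}. The branch contains a node $c_k$ beyond all its marked nodes, with $k>m$ and with diameter less than $1/m$. By the lemma, $c_k$ is marked in step $k$, a contradiction. So $y=y_\kappa=f(a_\kappa)$ for some chain $\kappa$.

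The statements about $f'$ were proved above. If $f^{-1}$ had derivatives in all directions at a point $f(x)$, then $f'(x)$ would be surjective by the chain rule. But a compact operator cannot map onto an infinite dimensional Banach space.
\end{proof}

\section{Example: A polynomial homeomorphism of an LB-space}\label{sec:LB}

We start from a cusp and enlarge its image by one compact set at a time.

\begin{lemma}\label{lem:P}
The polynomial $P\colon s'\to s'$, $P(w)_j:=w_j^2-w_{2j}$, is continuous and proper. If $P(w)=0$, then $|w_j|\le1$ for all $j$.
\end{lemma}

\begin{proof}
Each box is mapped continuously into a box, so $P$ is continuous. Let $P(w)\in B_m$ and put $u_j:=|w_j|/(mj^m)$. Then $2^mu_{2j}\ge u_j^2-1$. For $t_j:=u_j/2^{m+1}$, this shows that $t_j\ge2$ implies $t_{2j}\ge t_j^2$, and hence $t_{2^nj}\ge2^{2^n}$ for all $n$. That is impossible for $w\in s'$. So $t_j<2$ for all $j$, and the closed set $P^{-1}(B_m)$ lies in a box. Finally, $P(w)=0$ gives $w_{2^nj}=w_j^{2^n}$, and polynomial growth forces $|w_j|\le1$.
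\end{proof}

\begin{proposition}[Adding a compact set to the image]\label{prop:extend}
Let $f\colon s'\to s'$ be an injective proper polynomial of degree at most $3$, and let $K\subseteq s'$ be compact. There is an injective proper polynomial $\tilde f\colon s'\times s'\to s'\times s'$ of degree at most $3$ such that $\tilde f(x,0)=(f(x),0)$ for all $x$, and whose image contains $K\times\{0\}$.
\end{proposition}

\begin{proof}
The set $f^{-1}(K)$ is compact. So $K_0:=K\cap f(s')$ is compact, and $f^{-1}$ maps it continuously into a box. Applying Tietze's theorem to each coordinate, we extend $f^{-1}|_{K_0}$ to a continuous map $\gamma$ from $K$ into the same box. The map $\rho(y):=y-f(\gamma(y))$ vanishes on $K_0$ and sends $K$ into some box $B_m$.

Let $\mathcal I$ be the separable Banach algebra of continuous functions on $K$ that vanish on $K_0$. Write $\mathbb F:=\Q(\sqrt{-1})$. Choose a countable dense $\mathbb F$-subalgebra $\mathcal B\subseteq\mathcal I$ which contains the coordinates $\rho_i$ of $\rho$ and is stable under multiplication by the coordinates $\gamma_i$ of $\gamma$. We define a sequence $(\phi_j)$ in the closed unit ball of $\mathcal B$ as follows: the $\phi_{4i-1}$ run through this whole ball, and
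\[
\phi_{4i-3}:=\rho_i/(mi^m),\qquad\phi_{2j}:=\phi_j^2 .
\]
This gives a map $\phi=(\phi_j)\colon K\to s'$. The continuous linear map $L\colon s'\to s'$, $(Lw)_i:=mi^mw_{4i-3}$, satisfies $L\circ\phi=\rho$. Put
\[
S:=(s'\times\{0\})\cup\{(\gamma(y),\phi(y)):y\in K\setminus K_0\}.
\]
We claim that $S$ is the set of all $(x,w)\in s'\times s'$ which satisfy the following countable system, where $\alpha,\beta\in\mathbb F$:
\begin{align}
w_c&=\alpha w_a+\beta w_b&&\text{whenever }\phi_c=\alpha\phi_a+\beta\phi_b,\label{eq:lin}\\
w_c&=w_aw_b&&\text{whenever }\phi_c=\phi_a\phi_b,\label{eq:mult}\\
\alpha w_c&=x_iw_a&&\text{whenever }\alpha\phi_c=\gamma_i\phi_a.\label{eq:mod}
\end{align}
The equations hold on $S$. Conversely, let $(x,w)$ be a solution with $w\ne0$. Every element of $\mathcal B$ has the form $\alpha\phi_a$. By \eqref{eq:lin} and \eqref{eq:mult}, $\chi(\alpha\phi_a):=\alpha w_a$ is a well-defined homomorphism of $\mathbb F$-algebras $\mathcal B\to\C$. The equations \eqref{eq:mult} include $P(w)=0$, so $|w_j|\le1$ for all $j$ by Lemma~\ref{lem:P}. Therefore $\chi$ is bounded and extends to a non-zero character of $\mathcal I$. Such a character is evaluation at a point $y\in K\setminus K_0$. Thus $w=\phi(y)$. Applying \eqref{eq:mod} with an index $a$ for which $w_a\ne0$ gives $x=\gamma(y)$. This proves the claim.

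Write the system in the form $Q=0$, for a countable family of polynomials $Q$ of degree at most $2$. Let $r_1,r_2,\dots$ enumerate all polynomials $Q$, $x_iQ$ and $w_iQ$. Define
\[
R(x,w)_n:=\frac{r_n(x,w)}{1+\max_{B_n\times B_n}|r_n|}.
\]
On each product of boxes, these coordinates are continuous and uniformly bounded. So $R\colon s'\times s'\to s'$ is a continuous polynomial of degree at most $3$. It vanishes on $S$. If $z\notin S$, then $Q(z)\ne0$ for some $Q$, and the coordinates of $z$ can be recovered from $R(z)$ by division. Hence $R(z)=R(z')$ and $z\notin S$ imply $z=z'$. Now put
\[
\tilde f(x,w):=\big(f(x)+Lw,\ (P(w),R(x,w))\big),
\]
where the second component is regarded as an element of $s'$ by interlacing.

We have $\tilde f(x,0)=(f(x),0)$, and $\tilde f(\gamma(y),\phi(y))=(y,0)$ for $y\in K\setminus K_0$. So the image contains $K\times\{0\}$, and $\tilde f$ is injective on $S$. By the property of $R$, it is injective everywhere.

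If $\tilde f(x,w)$ stays in a compact set, then so does $w$, by Lemma~\ref{lem:P}. Then $f(x)$ stays in a compact set, and so does $x$. Thus $\tilde f$ is proper.
\end{proof}

\begin{proof}[Proof of Theorem~C]
The polynomial
\[
f_1\colon s'\to s',\qquad f_1(x):=(x_1^2,x_1^3,x_2,x_3,\dots),
\]
is injective and proper, and $f_1'(0)e_1=0$. Using $(s')^k\cong s'$ and Proposition~\ref{prop:extend}, we recursively obtain injective proper polynomials $f_k\colon(s')^k\to(s')^k$ of degree at most $3$, such that $f_{k+1}$ extends $f_k$ and its image contains $K_k:=(B_k)^k\times\{0\}$.

Their union is a polynomial bijection $f\colon E\to E$. It is continuous on compact sets and hence continuous. As $f_{k+1}$ is injective and proper, $f^{-1}$ is continuous on $K_k$. Every compact subset of $E$ lies in some $K_k$, so $f^{-1}$ is continuous. Finally, $f'(0)e_1=0$, so by the chain rule $f^{-1}$ is not analytic.
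\end{proof}

\section{Applications to germs, graphs and direct limits}\label{sec:germs}

\subsection*{Germs of diffeomorphisms}
As in \cite{Dah}, let $\EndGerm(K,X)$ be the monoid of germs around $K$ of analytic $X$-valued maps that fix $K$ pointwise. Its group of units is $\DiffGerm(K,X)$.

\begin{proof}[Proof of Corollary~D]
A diffeomorphism between open sets is injective and open. Conversely, an injective and open analytic map is a homeomorphism onto an open set, and so it is a diffeomorphism by Theorem~A. For the last assertion, take $f$ from Theorem~B with $Y=\ell^2$. Its germ lies in $\EndGerm(\{0\},\ell^2)$, and it is not a unit because $f'(0)=0$.
\end{proof}

\subsection*{Two criteria for analyticity}
\begin{corollary}[Analytic graphs]
Let $Y$ and $Z$ be Hilbert spaces and let $V\subseteq Y$ be open. A continuous map $\gamma\colon V\to Z$ whose graph is a complex submanifold of $V\times Z$ is analytic.
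\end{corollary}

\begin{proof}
Let $(f,h)\colon U\to V\times Z$ be a local analytic parametrization of the graph, where $U$ is open in a Hilbert space. Since $\gamma$ is continuous, $f$ is a homeomorphism onto an open subset of $V$. There, $\gamma=h\circ f^{-1}$ is analytic by Theorem~A.
\end{proof}

In contrast to Theorem~C, maps between LB-spaces that respect the steps behave well.

\begin{corollary}[Inverse mappings on LB-spaces]
Let $E=\bigcup_nE_n$ and $F=\bigcup_nF_n$ be Hausdorff locally convex direct limits of ascending sequences of Hilbert spaces, where the bonding maps of $F$ have norm at most $1$. Let $V_n$ be the open unit ball of $F_n$, and let $U_n\subseteq E_n$ be bounded open sets with $U_n\subseteq U_{n+1}$. If $f\colon\bigcup_nU_n\to\bigcup_nV_n$ restricts to an analytic homeomorphism $U_n\to V_n$ for each $n$, then $f^{-1}\colon\bigcup_nV_n\to E$ is analytic.
\end{corollary}

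\begin{proof}
By Theorem~A, $f^{-1}$ is analytic on each $V_n$, and it is bounded there. Dahmen's criterion \cite[Theorem A]{Dah} states that a map on $\bigcup_nV_n$ with these two properties is analytic.
\end{proof}

\end{document}
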